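\documentclass[12pt]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wh}{\widehat}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\Mmax}{\MMM_{\max}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lock}{Lock}
\DeclareMathOperator{\lock}{lock}
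\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Df}{Def}

\begin{document}

\title[Maximizing measures for rational maps]{Maximizing measures and periodic orbits for rational maps and non-uniformly hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Typically Periodic Optimization Conjecture for all topological Collet--Eckmann rational maps, in the spherical metric and for every H\"older exponent in $(0,1]$. This follows from a dichotomy that needs no expansion hypothesis. For every rational map, and for every $C^{1+\beta}$ self-map of a closed manifold, a Baire generic H\"older potential either is locked on a periodic orbit, or has only ergodic maximizing measures with a zero Lyapunov exponent. The second alternative cannot be removed: for the Feigenbaum polynomial, and for a rational map whose Julia set is the whole sphere, one nonatomic measure is the unique maximizing measure on an open set of potentials.
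\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T\colon X\to X$ be a continuous map on a compact metric space $(X,d)$. An invariant probability measure is \emph{maximizing} for a potential $\phi\colon X\to\R$ if it gives $\phi$ the largest possible integral. The Typically Periodic Optimization (TPO) Conjecture goes back to B.~R.~Hunt, E.~Ott, and Guocheng~Yuan \cite{HO96,YH99}. It predicts that for a sufficiently chaotic map, a typical regular potential is maximized on a periodic orbit. G.~Contreras \cite{Co16} proved it for Lipschitz potentials over open distance-expanding maps, building on \cite{BQ07,Mo08,QS12}. Wen~Huang, Zeng~Lian, Xiao~Ma, Leiye~Xu, and Yiwei~Zhang \cite{HLMXZ25} extended it to uniformly hyperbolic systems.

Critical points were first admitted by Zhiqiang~Li and Yiwei~Zhang \cite{LZ25}, who proved the conjecture for expanding Thurston maps in visual metrics. In the spherical metric they obtained the full statement for Latt\`es maps. For the other postcritically-finite rational maps without periodic critical points, they obtained it in little H\"older spaces of sufficiently small exponent \cite[Theorems~1.3 and~1.5]{LZ25}. They pointed to topological Collet--Eckmann maps as a natural next class. On the interval, Bing~Gao and Rui~Gao \cite{GG24} treated Collet--Eckmann S-unimodal maps, except when the critical point is recurrent and its $\omega$-limit set is uniquely ergodic without periodic points. In both works the essential step takes place on a compact invariant set that avoids the critical points.

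More recent work concerns joint perturbations of hyperbolic maps and potentials \cite{HHJL26}, prevalence for subshifts of finite type \cite{HKL26}, and general shift spaces, where TPO can fail \cite{HJXZ26a,HJXZ26b}. In this paper we place no restriction on the recurrence of critical points, or on their position relative to the supports of maximizing measures.

\subsection{Main results}
For $\alpha\in(0,1]$, let $\Lip(X,d^\alpha)$ be the Banach space of real $\alpha$-H\"older functions. Its closed subspace $\lip(X,d^\alpha)$ consists of the functions whose modulus of continuity is $o(r^\alpha)$. A potential belongs to $\Lock(X,d^\alpha)$ if one periodic orbit carries the unique maximizing measure of every potential near it in $\Lip(X,d^\alpha)$. The subset $\lock(X,d^\alpha)$ of $\lip(X,d^\alpha)$ is defined in the same way. Both are open by definition.

Rational maps have degree at least $2$. We write $J(f)$ for the Julia set and $\sigma$ for the chordal metric, which is bi-Lipschitz equivalent to the spherical metric.

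\begin{theorem}[{\bf Generic locking for topological Collet--Eckmann maps}]\label{t_TCE}
Let $f$ be a topological Collet--Eckmann rational map, and let $X$ be $J(f)$ or $\wh\C$. Then the following statements hold:
\begin{enumerate}
\item[(i)] For each $\alpha\in(0,1]$, the set $\Lock(X,\sigma^\alpha)$ is open and dense in $\Lip(X,\sigma^\alpha)$.
\item[(ii)] For each $\alpha\in(0,1)$, the set $\lock(X,\sigma^\alpha)$ is open and dense in $\lip(X,\sigma^\alpha)$.
\item[(iii)] The set $C^1(\wh\C)\cap\Lock(\wh\C,\sigma)$ is open and dense in $C^1(\wh\C)$.
\end{enumerate}
\end{theorem}

This contains Theorems~1.3 and~1.5 of \cite{LZ25}. The class includes all postcritically-finite, semi-hyperbolic, and Collet--Eckmann maps \cite{PRS03}, and a set of non-hyperbolic maps of positive Lebesgue measure \cite{As13}. As in \cite[Theorem~1.6]{LZ25}, a locked potential $\phi$ has a unique ground state. Indeed, an equilibrium state for $t\phi$ misses the maximal integral of $\phi$ by at most $t^{-1}\log\deg f$, so these states converge to the periodic measure as $t\to+\infty$.

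Theorem~\ref{t_TCE} comes from a result with no dynamical hypothesis. An ergodic measure of a smooth map is \emph{hyperbolic} if none of its Lyapunov exponents is zero. The value $-\infty$ is allowed.

\begin{theorem}[{\bf Periodic orbit or zero exponent}]\label{t_smooth}
Let $f$ be a $C^{1+\beta}$ self-map of a closed Riemannian manifold $(M,d)$, where $\beta\in(0,1]$. Let $X\subseteq M$ be a nonempty compact set with $f(X)\subseteq X$. Assume that the closure $Y$ of the set of periodic points in $M\setminus X$ meets $X$ in an at most countable set. Then for each $\alpha\in(0,1]$, every $\phi$ in some residual subset of $\Lip(X,d^\alpha)$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $\phi\in\Lock(X,d^\alpha)$.
\item[(b)] Every ergodic $\phi$-maximizing measure is nonatomic and has a zero Lyapunov exponent.
\end{enumerate}
In particular, if every nonatomic ergodic measure on $X$ is hyperbolic, then $\Lock(X,d^\alpha)$ is open and dense.
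\end{theorem}

The condition on $Y$ is vacuous for $X=M$. It holds for every Julia set, since the Fatou set contains only finitely many periodic points. It also holds for every $C^{1+\beta}$ interval map, extended to a circle. All ergodic measures of a Collet--Eckmann S-unimodal map have positive exponent \cite{NS98,BK98}, so for these maps the theorem removes the extra hypothesis in \cite{GG24}.

\begin{cor}[{\bf Generic zero entropy}]\label{c_entropy}
Let $f\colon X\to X$ be a rational map on $J(f)$ or $\wh\C$, a $C^{1+\beta}$ map of an interval or a circle, or a $C^{1+\beta}$ diffeomorphism of a closed surface. For each $\alpha\in(0,1]$ and each potential in a residual subset of $\Lip(X,d^\alpha)$, all maximizing measures have zero entropy.
\end{cor}

One may hope that TPO holds on every Julia set. It does not.

\begin{theorem}[{\bf Robust non-periodic maximization}]\label{t_fail}
Let $f$ be the Feigenbaum quadratic polynomial, or the map
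\[
f(z)=b\cdot\frac{4z(1-z^2)}{(1+z^2)^2}
\]
for a suitable $b\in(0,1)$, for which $J(f)=\wh\C$. Then there is a nonatomic invariant measure $\mu$ with the following property. For each $\alpha\in(0,1]$, it is the unique maximizing measure of all potentials in a nonempty open subset of $\Lip(J(f),\sigma^\alpha)$.
\end{theorem}

We do not know whether TPO fails on $J(f)$ whenever $J(f)$ carries a nonatomic ergodic measure of zero exponent. Our results concern topological genericity and do not address prevalence.

The core of the paper is a metric statement. Let
\[
\wh X=\bigl\{\wh x=(x_i)_{i\in\Z}\in X^{\Z}: T(x_i)=x_{i+1}\text{ for all }i\bigr\}
\]
be the natural extension, with shift $\wh T$ and projection $\pi(\wh x)=x_0$. Each $T$-invariant measure $\nu$ has a unique $\wh T$-invariant lift $\wh\nu$. We call a compact set $\Lambda\subseteq\wh X$ a \emph{closing block} if there are $C_0,r_0>0$ with the following property. Whenever $n\geq1$, both $\wh x$ and $\wh T^n\wh x$ lie in $\Lambda$, and $d(x_0,x_n)\leq r_0$, there is $y\in X$ with
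\begin{equation}\label{e_closing}
T^n y=y\qquad\text{and}\qquad \sum_{i=0}^{n-1}d(x_i,T^iy)\leq C_0\,d(x_0,x_n).
\end{equation}

\begin{theorem}[{\bf Locking from a closing block}]\label{t_block}
Let $T$ be a continuous map on a compact metric space $(X,d)$, and let $\Lambda$ be a closing block. The potentials outside $\Lock(X,d)$ that have a maximizing measure $\nu$ with $\wh\nu(\Lambda)\geq 0.999$ form a closed nowhere dense subset of $\Lip(X,d)$.
\end{theorem}

The case $\Lambda=\wh X$ gives a new proof of the theorem of Contreras. It uses no sub-actions, no entropy, and no Bressaud--Quas lemma.

\subsection{Strategy and plan of the paper}
Suppose that a ball of potentials has no periodic maximizing measures, while each of its members has a maximizing measure that mostly lies on $\Lambda$. Start with a nearly maximizing orbit $\O$ of large period $p$, and subtract $\epsilon\, d(\cdot,\O)$ from the potential. The new maximizing measure concentrates near $\O$. Kac's formula and \eqref{e_closing} then give a much better orbit, whose period is larger by at most a small factor. The difficulty is to stop this growth of the period. We add a quadratic function of the frequencies of visits to some small sets. After a bounded number of steps these frequencies are determined so accurately that they determine the period. A continuation argument then makes the best orbit of that period maximizing.

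Several ingredients have precedents. Perturbation by the distance to a periodic orbit appears in \cite{YH99,QS12}, and its use to concentrate maximizing measures in \cite{Mo08}. A descent on periods is central to \cite{HLMXZ25}. Baire's theorem is applied to countable families of subsystems in \cite{HJXZ26a}. Visit frequencies of competing orbits are compared in \cite{HKL26}. Our quadratic term is the classical farthest-point device for exposing a point of a convex set. Section~\ref{s_closing} proves a version of A.~Katok's closing lemma \cite{Ka80} that allows critical points.

Sections~\ref{s_notation}--\ref{s_assumptions} fix notation, background, and hypotheses. Theorem~\ref{t_block} is proved in Sections~\ref{s_deficit} and~\ref{s_block}. Closing blocks are constructed in Section~\ref{s_closing}, and the results on generic potentials follow in Section~\ref{s_generic}. Section~\ref{s_fail} proves Theorem~\ref{t_fail}.

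\section{Notation}\label{s_notation}

We write $\MMM(X,T)$ for the set of invariant Borel probability measures, $|\psi|_d$ for the Lipschitz constant of $\psi$, and
\[
S_n\psi=\sum_{i=0}^{n-1}\psi\circ T^i,\qquad
\langle\psi,\nu\rangle=\int\psi\,\mathrm d\nu,\qquad
Q(\psi)=\max_{\nu\in\MMM(X,T)}\langle\psi,\nu\rangle.
\]
The function $Q$ is continuous in the uniform norm. The \emph{deficit} of $\nu$ is
\[
\df_\psi(\nu)=Q(\psi)-\langle\psi,\nu\rangle\geq0,
\]
and $\Mmax(\psi)$ is the set of measures of deficit zero. In these notations a periodic orbit $\O$ stands for the invariant probability measure on it. The set of continuous potentials maximized by some periodic orbit is $\sP(X)$. Euclidean norms and the associated operator norms are denoted by $\|\cdot\|$.

\section{Preliminaries}\label{s_prelim}

\subsection{The locking property}
The next lemma is from \cite{YH99,BZ15}. We include its short proof.

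\begin{lemma}\label{l_lock}
Let $T$ be a continuous map on a compact metric space $(X,d)$, and let $\O$ be a periodic orbit. There is $C_\O>0$ such that
\[
\langle\psi,\nu\rangle-\langle\psi,\O\rangle\leq C_\O|\psi|_d\,\langle d(\cdot,\O),\nu\rangle
\]
for all $\psi\in\Lip(X,d)$ and $\nu\in\MMM(X,T)$. Consequently $\sP(X)\cap\Lip(X,d)$ lies in the closure of $\Lock(X,d)$.
\end{lemma}

\begin{proof}
Let $p=\card\O$. Choose $\lambda>0$ so that if $z\in\O$ and $d(x,z)<\lambda$, then $T^iz$ is a point of $\O$ nearest to $T^ix$ for $0\leq i<p$. If $d(x,\O)<\lambda$, then $S_p\psi(x)-p\langle\psi,\O\rangle\leq|\psi|_d\sum_{i<p}d(T^ix,\O)$. Otherwise the left-hand side is at most $p|\psi|_d\diam(X)\,d(x,\O)/\lambda$. Integration gives the inequality. Hence, if $\O$ maximizes $\phi$ and $C_\O|\psi|_d<t$, then $\O$ uniquely maximizes $\phi-t\,d(\cdot,\O)+\psi$.
\end{proof}

\subsection{Topological Collet--Eckmann maps}
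By the Main Theorem of F.~Przytycki, J.~Rivera-Letelier, and S.~Smirnov \cite{PRS03}, the topological Collet--Eckmann condition is equivalent to each of the following, and either may serve as its definition.
\begin{enumerate}
\item The Lyapunov exponents of invariant probability measures on $J(f)$ have a positive lower bound.
\item There are $r>0$ and $\lambda>1$ such that for all $x\in J(f)$ and $n\geq1$, each component of $f^{-n}(B(x,r))$ has diameter at most $\lambda^{-n}$.
\end{enumerate}

\begin{lemma}\label{l_TCE}
Every ergodic measure on $\wh\C$ of a topological Collet--Eckmann map is hyperbolic.
\end{lemma}

\begin{proof}
By conformality the two exponents coincide, so (1) covers measures on $J(f)$. There is no rotation domain. Otherwise a ball centered on its boundary would contain an arc in the domain, whose pullbacks along the cycle of domains do not shrink, contrary to (2). By the classification of Fatou components and Poincar\'e recurrence, every remaining ergodic measure lies on an attracting cycle.
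\end{proof}

\subsection{Tempered dichotomies}
We use the following standard consequence of the multiplicative ergodic theorem. For possibly singular matrices it is due to D.~Dragi\v{c}evi\'c and G.~Froyland \cite[Section~2]{DF18}.

\begin{prop}\label{p_dichotomy}
Let $S$ be an ergodic automorphism of a Lebesgue probability space. Let $A$ be a bounded measurable function into square matrices, and put $A^n(\omega)=A(S^{n-1}\omega)\cdots A(\omega)$. Suppose that $0$ is not a Lyapunov exponent. Then there are $\chi>0$ and measurable projections $P(\omega)$ such that, almost everywhere, $A(\omega)P(\omega)=P(S\omega)A(\omega)$, and $A(\omega)$ maps $\ker P(\omega)$ isomorphically onto $\ker P(S\omega)$. Moreover, for each $\kappa>0$ there is a finite measurable function $K$ with $K(S^j\omega)\leq e^{\kappa|j|}K(\omega)$ and
\[
\|A^n(\omega)P(\omega)\|\leq K(\omega)e^{-\chi n},\qquad
\|A^{-n}(\omega)(I-P(\omega))\|\leq K(\omega)e^{-\chi n}
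\]
for $n\geq0$. Negative iterates are taken along the kernels of $P$.
\end{prop}

\section{The Assumptions}\label{s_assumptions}

Throughout Sections~\ref{s_deficit} and~\ref{s_block} we put
\[
\eta=10^{-3},\qquad\theta=\frac{1+\eta}{1-2\eta},
\]
so that $\theta^{26}<1.1$ and $1.1\,\theta<1.2$. We will show that the following hypotheses are contradictory.

\begin{assumptions}\quad
\begin{enumerate}
\item $T$ is a continuous map on a compact metric space $(X,d)$, and $\Lambda$ is a closing block with constants $C_0$ and $r_0$.
\item For some $\phi\in\Lip(X,d)$ and $\epsilon_0>0$, every member of $\cU=\{\psi:|\psi-\phi|_d\leq\epsilon_0\}$ has a maximizing measure in
\[
\cN=\{\nu\in\MMM(X,T):\wh\nu(\Lambda)\geq1-\eta\}.
\]
\item $\cU\cap\sP(X)=\emptyset$.
\end{enumerate}
\end{assumptions}

We fix the constant $C=1+2\eta^{-1}C_0(|\phi|_d+\epsilon_0)$. For $\nu\in\MMM(X,T)$ we define a measure on $X$ by $\nu^\Lambda(B)=\wh\nu(\Lambda\cap\pi^{-1}B)$. Thus $\nu^\Lambda\leq\nu$, and the difference has mass at most $\eta$ if $\nu\in\cN$.

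\section{Periodic orbits with small deficit}\label{s_deficit}

The Assumptions are in force in this section.

\subsection{Closing first returns}

\begin{lemma}\label{l_cut}
Let $\psi\in\cU$, $\nu\in\Mmax(\psi)$, and $r\in(0,r_0]$. Let $B\subseteq X$ be a Borel set with $\diam B\leq r$ and $\nu^\Lambda(B)>0$. Then there is a periodic orbit $\O$ with
\[
\card\O\leq\frac{1+\eta}{\nu^\Lambda(B)}\qquad\text{and}\qquad \card\O\cdot\df_\psi(\O)\leq Cr.
\]
\end{lemma}

\begin{proof}
Let $E=\Lambda\cap\pi^{-1}B$, and let $n(\wh x)$ be the first return time to $E$. For almost every $\wh x\in E$, \eqref{e_closing} gives a periodic orbit $\O(\wh x)$ with at most $n(\wh x)$ points and
\[
0\leq n(\wh x)\df_\psi(\O(\wh x))\leq D(\wh x):=n(\wh x)Q(\psi)-S_{n(\wh x)}\psi(x_0)+C_0|\psi|_d\,r.
\]
The set $E^*=\bigcup_{j\in\Z}\wh T^jE$ is invariant. The integrals of $Q(\psi)-\psi\circ\pi$ over $E^*$ and over its complement are therefore nonnegative. Their sum is zero, so both vanish. Kac's formula gives
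\[
\int_E n\,\mathrm d\wh\nu=\wh\nu(E^*)\leq1,\qquad
\int_E D\,\mathrm d\wh\nu=C_0|\psi|_d\,r\,\wh\nu(E)\leq\frac\eta2\,Cr\,\wh\nu(E).
\]
By Markov's inequality, the sets $\{n>(1+\eta)/\wh\nu(E)\}$ and $\{D>Cr\}$ have relative measures in $E$ at most $1/(1+\eta)$ and $\eta/2$. These numbers have sum less than $1$, so we can choose $\wh x$ outside both sets.
\end{proof}

\subsection{Choice of a scale}

\begin{lemma}\label{l_scale}
There are arbitrarily large integers $p$ with the following property. Put $\epsilon=p^{-1/2}$. Then there are $R\in(0,r_0]$, a potential $\psi_0$, and a periodic orbit $\O_0$ such that $\cV=\{\psi:|\psi-\psi_0|_d\leq30\epsilon\}$ is contained in $\cU$ and:
\begin{enumerate}
\item[(i)] $\card\O_0=p$ and $\df_{\psi_0}(\O_0)\leq CR/p$.
\item[(ii)] If $\psi\in\cV$ and $\card\O\cdot\df_\psi(\O)\leq CR$, then $\card\O>0.9p$.
\item[(iii)] If $\psi\in\cV$, $\nu\in\Mmax(\psi)$, and $B$ is a Borel set with $\diam B\leq R$, then $\nu^\Lambda(B)\leq1.12/p$.
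\item[(iv)] Let $\psi\in\cV$, $\nu\in\cN\cap\Mmax(\psi)$, and $0<\rho\leq R/2$. If a finite set $Z$ satisfies $\nu\{d(\cdot,Z)>\rho\}\leq\eta$, then some periodic orbit $\O$ satisfies
\[
\card\O\leq\theta\card Z\qquad\text{and}\qquad\df_\psi(\O)\leq4C\rho/p.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $R\in(0,r_0]$ and $t\in[0,\epsilon_0]$, let $p_R(t)$ be the least period of an orbit $\O$ such that $\card\O\cdot\df_\psi(\O)\leq CR$ for some $\psi$ with $|\psi-\phi|_d\leq t$. It is finite by Lemma~\ref{l_cut}, and it is nonincreasing in $t$.

We have $p_R(\epsilon_0)\to\infty$ as $R\to0$. Otherwise there would be potentials in $\cU$ and orbits of one fixed period with deficits tending to zero. After adding constants and passing to a subsequence, the potentials converge uniformly to a member of $\cU$, by the Arzel\`a--Ascoli theorem. A limit of the orbits maximizes this potential, contrary to Assumption~(3).

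Take $R$ so small that $600\,p_R(\epsilon_0)^{-1/2}\leq\epsilon_0$. Put $t_0=0$ and $t_{j+1}=t_j+30\,p_R(t_j)^{-1/2}$, and stop at the first $j$ with $p_R(t_{j+1})>0.9\,p_R(t_j)$. Up to and including that index,
\[
t_{j+1}\leq\frac{30\,p_R(t_j)^{-1/2}}{1-\sqrt{0.9}}\leq600\,p_R(\epsilon_0)^{-1/2}\leq\epsilon_0,
\]
so the procedure is well defined. It stops because periods are positive integers. Let $p=p_R(t_j)\geq p_R(\epsilon_0)$, and let $\psi_0$ and $\O_0$ realize this value. Then $\cV\subseteq\cU$, and (i) and (ii) hold.

Statement (iii) follows from (ii) and Lemma~\ref{l_cut}, since $(1+\eta)/0.9<1.12$. In (iv), some closed ball of radius $\rho$ centered in $Z$ has $\nu^\Lambda$-measure at least $(1-2\eta)/\card Z$. Lemma~\ref{l_cut} gives an orbit with $\card\O\leq\theta\card Z$ and $\card\O\cdot\df_\psi(\O)\leq2C\rho\leq CR$. By (ii) it has more than $0.9p$ points, and the bound on its deficit follows.
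\end{proof}

We now fix these objects with $p$ large. Every inequality below that requires a large $p$ holds once $p$ exceeds a number depending only on $C$.

\subsection{Improving an orbit}\label{ss_improve}
Let $s\geq0$, and let $g_1,\dots,g_m$ be nonnegative Lipschitz functions with
\begin{equation}\label{e_g}
\sum_j g_j\leq1\qquad\text{and}\qquad 2s|g_j|_d\leq\epsilon\quad\text{for all }j.
\end{equation}
For $\nu\in\MMM(X,T)$ write $g(\nu)=(\langle g_j,\nu\rangle)_j\in\R^m$, and define
\[
\Phi_\psi(\nu)=\langle\psi,\nu\rangle+s\|g(\nu)\|^2,\qquad
\Df_\psi(\nu)=\max\Phi_\psi-\Phi_\psi(\nu).
\]
For each $\psi$ choose a maximizer $\nu_\psi$ of $\Phi_\psi$. Put $a(\psi)=g(\nu_\psi)$ and $\psi^\sharp=\psi+2s\sum_j a_j(\psi)g_j$. By \eqref{e_g}, $|\psi^\sharp-\psi|_d\leq\epsilon$. Furthermore,
\[
\langle\psi^\sharp,\nu\rangle=\Phi_\psi(\nu)-s\|g(\nu)-a(\psi)\|^2+s\|a(\psi)\|^2.
\]
This expression is largest at $\nu_\psi$. Hence
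\begin{equation}\label{e_sharp}
\df_{\psi^\sharp}(\nu)=\Df_\psi(\nu)+s\|g(\nu)-a(\psi)\|^2.
\end{equation}
When $s=0$ we simply have $\psi^\sharp=\psi$ and $\Df=\df$.

\begin{lemma}\label{l_improve}
Let $|\psi-\psi_0|_d\leq28\epsilon$ and $0<\gamma\leq CR/p$. Let $\O$ be a periodic orbit with $\Df_\psi(\O)\leq\gamma$, and put $\varphi=\psi-\epsilon\,d(\cdot,\O)$. Then
\begin{equation}\label{e_penalty}
\Df_\varphi(\nu)\geq\Df_\psi(\nu)+\epsilon\langle d(\cdot,\O),\nu\rangle-\gamma\qquad\text{for all }\nu\in\MMM(X,T).
\end{equation}
Moreover, there is a periodic orbit $\O'$ with
\[
\card\O'\leq\theta\card\O\qquad\text{and}\qquad\Df_\varphi(\O')\leq\df_{\varphi^\sharp}(\O')\leq p^{-1/3}\gamma.
\]
\end{lemma}

\begin{proof}
We have $\max\Phi_\varphi\geq\Phi_\varphi(\O)=\Phi_\psi(\O)\geq\max\Phi_\psi-\gamma$, which gives \eqref{e_penalty}. Since $\varphi^\sharp\in\cV$, there is $\nu\in\cN\cap\Mmax(\varphi^\sharp)$. By \eqref{e_sharp}, $\Df_\varphi(\nu)=0$, so \eqref{e_penalty} yields $\langle d(\cdot,\O),\nu\rangle\leq\gamma/\epsilon$. Therefore $\nu\{d(\cdot,\O)>\rho\}\leq\eta$ for
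\[
\rho=\frac{\gamma}{\eta\epsilon}\leq\frac{CR}{\eta\sqrt p}\leq\frac R2.
\]
Lemma~\ref{l_scale}~(iv) gives an orbit $\O'$ with $\card\O'\leq\theta\card\O$ and $\df_{\varphi^\sharp}(\O')\leq4C\eta^{-1}p^{-1/2}\gamma\leq p^{-1/3}\gamma$. The remaining inequality follows from \eqref{e_sharp}.
\end{proof}

\section{Proof of Theorem~\ref{t_block}}\label{s_block}

\begin{prop}\label{p_contradiction}
The Assumptions in Section~\ref{s_assumptions} cannot all hold.
\end{prop}

\begin{proof}
Suppose that they do, and keep the notation of Section~\ref{s_deficit}.

\smallskip
\emph{Step 1: a very small deficit.} Starting from $\psi_0$ and $\O_0$, apply Lemma~\ref{l_improve} ten times with $s=0$. We obtain potentials $\psi_{i+1}=\psi_i-\epsilon\,d(\cdot,\O_i)$ and orbits $\O_{i+1}$. The orbit $Z=\O_{10}$ satisfies
\[
\card Z\leq\theta^{10}p\qquad\text{and}\qquad\df_{\psi_{10}}(Z)\leq CRp^{-13/3}\leq Rp^{-4}.
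\]

\emph{Step 2: fixing the frequencies.} Put $w=Rp^{-2}$ and $s=Rp^{-4}$. Join two points of $Z$ if their distance is less than $4w$, and let $Z_1,\dots,Z_m$ be the components of the resulting graph. Their open $2w$-neighborhoods $B_1,\dots,B_m$ are pairwise disjoint, and $\diam B_j\leq4w\card Z\leq R$. Define
\[
g_j=\min\bigl\{1,\,(2-d(\cdot,Z_j)/w)_+\bigr\}.
\]
This function equals $1$ within distance $w$ of $Z_j$ and vanishes outside $B_j$. Since $|g_j|_d\leq1/w$, condition \eqref{e_g} holds. From now on, the notation of Subsection~\ref{ss_improve} refers to these $s$ and $g_j$.

As $0\leq\|g(\nu)\|\leq1$, we have $\Df_{\psi_{10}}(Z)\leq2s$. Apply Lemma~\ref{l_improve} sixteen more times, with $\gamma_i=2sp^{-(i-10)/3}$ for $10\leq i\leq25$. Put
\[
\xi=\psi_{26}^\sharp,\qquad a=a(\psi_{26}),\qquad\O'=\O_{26}.
\]
Then $|\xi-\psi_0|_d\leq27\epsilon$, $\card\O'\leq1.1p$, and $\df_\xi(\O')\leq2sp^{-16/3}\leq sp^{-5}$.

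Call an invariant measure $\nu$ \emph{competitive} if $\df_\xi(\nu)\leq sp^{-5}$. Adding the inequalities \eqref{e_penalty} and using $\sum\gamma_i\leq3s$, we get $\Df_{\psi_{26}}(\nu)\geq\epsilon\langle d(\cdot,Z),\nu\rangle-3s$. By \eqref{e_sharp}, every competitive measure therefore satisfies
\begin{equation}\label{e_competitive}
\langle d(\cdot,Z),\nu\rangle\leq4s/\epsilon=4wp^{-3/2}\qquad\text{and}\qquad\|g(\nu)-a\|\leq p^{-5/2}.
\end{equation}

\emph{Step 3: fixing the period.} Let $\O$ be a competitive orbit with $\card\O\leq1.2p$. We claim that $\card\O=\card\O'$.

By \eqref{e_competitive}, every point of $\O$ lies within distance $4.8wp^{-1/2}\leq w$ of $Z$. Hence the integers $N_j(\O)=\card(\O\cap B_j)$ satisfy
\begin{equation}\label{e_count}
\Bigl|\frac{N_j(\O)}{\card\O}-a_j\Bigr|\leq p^{-5/2}\qquad\text{for all }j.
\end{equation}
This applies to $\O'$ as well. We show that $N_j(\O')=1$ for some $j$.

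Take $\nu\in\cN\cap\Mmax(\xi)$. By \eqref{e_sharp} we have $g(\nu)=a$, and by \eqref{e_competitive} we have $\nu\{d(\cdot,Z)>w\}\leq\eta$. Together with Lemma~\ref{l_scale}~(iii), this shows that the numbers $b_j=\int g_j\,\mathrm d\nu^\Lambda$ satisfy
\[
\sum_jb_j\geq1-2\eta\qquad\text{and}\qquad b_j\leq\min\{a_j,\,1.12/p\}.
\]
If $N_j(\O')=0$, then $b_j\leq p^{-5/2}$. If $N_j(\O')\geq2$, then $a_j\geq2/(1.1p)-p^{-5/2}\geq1.8/p$, so $b_j\leq2a_j/3$. Were these the only cases, we would have $\sum_jb_j\leq2/3+1.1p^{-3/2}<1-2\eta$.

So fix $j$ with $N_j(\O')=1$. By \eqref{e_count},
\[
|N_j(\O)\card\O'-\card\O|\leq2p^{-5/2}\cdot1.1p\cdot1.2p<1.
\]
Thus $\card\O$ is a multiple of $\card\O'$. Lemma~\ref{l_scale}~(ii) gives $\card\O'>0.9p$, while $\card\O\leq1.2p$. The claim follows.

Let $\O_*$ maximize $\langle\xi,\O\rangle$ among the orbits with at most $1.2p$ points. It exists because the fixed point set of each $T^n$ is compact. It is competitive, since $\O'$ is. The claim gives $\card\O_*\leq1.1p$.

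\smallskip
\emph{Step 4: continuation.} For $\rho\geq0$ put
\[
\xi_\rho=\xi-\epsilon\,(d(\cdot,\O_*)-\rho)_+\in\cV,\qquad h(\rho)=Q(\xi_\rho)-\langle\xi,\O_*\rangle.
\]
Since $\xi_\rho=\xi$ on $\O_*$, we have $h\geq0$. We prove by induction that
\begin{equation}\label{e_h}
h(\rho)\leq\eta\epsilon\rho/2\qquad\text{for }\rho=R/2,\,R/4,\,R/8,\dots.
\end{equation}
For $\rho=R/2$ this holds because $h(\rho)\leq\df_\xi(\O_*)\leq Rp^{-9}$.

Assume \eqref{e_h} for $\rho$, and take $\nu\in\cN\cap\Mmax(\xi_{\rho/2})$. The function $\xi_\rho-\xi_{\rho/2}$ is nonnegative, and it equals $\epsilon\rho/2$ where $d(\cdot,\O_*)>\rho$. Therefore
\[
\frac{\epsilon\rho}2\,\nu\{d(\cdot,\O_*)>\rho\}\leq\langle\xi_\rho-\xi_{\rho/2},\nu\rangle\leq h(\rho)-h(\rho/2)\leq\frac{\eta\epsilon\rho}2.
\]
Lemma~\ref{l_scale}~(iv) now gives an orbit $\O$ with $\card\O\leq\theta\card\O_*\leq1.2p$ and
\[
Q(\xi_{\rho/2})-4C\rho/p\leq\langle\xi_{\rho/2},\O\rangle\leq\langle\xi,\O\rangle\leq\langle\xi,\O_*\rangle.
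\]
The last inequality is the defining property of $\O_*$. Hence $h(\rho/2)\leq4C\rho/p\leq\eta\epsilon\rho/4$, which completes the induction.

Letting $\rho\to0$ gives $h(0)=0$. So $\O_*$ maximizes $\xi_0\in\cU$, contrary to Assumption~(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_block}]
Since $\Lambda$ is closed, $\cN$ is weak$^*$ compact. Thus
\[
\mathscr E=\bigl\{\phi\in\Lip(X,d):\Mmax(\phi)\cap\cN\neq\emptyset\bigr\}\setminus\Lock(X,d)
\]
is closed. It is invariant under adding constants. If its interior were nonempty, that interior would contain a set $\cU$ as in Assumption~(2). By Lemma~\ref{l_lock}, the interior is disjoint from $\sP(X)$. All the Assumptions would then hold, contrary to Proposition~\ref{p_contradiction}.
\end{proof}

\section{A closing lemma for hyperbolic measures}\label{s_closing}

\begin{prop}\label{p_blocks}
Let $f$, $X$, and $\alpha$ be as in Theorem~\ref{t_smooth}. There is a countable family of closing blocks for $f$ on $(X,d^\alpha)$ such that every nonatomic hyperbolic ergodic measure $\nu$ on $X$ satisfies $\wh\nu(\Lambda)\geq0.999$ for some member $\Lambda$.
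\end{prop}

Embed $M$ smoothly in a Euclidean space. The Euclidean distance on $M$ is bi-Lipschitz equivalent to $d$, so we may use it instead. Extend $f$ to a tubular neighborhood by precomposing it with the nearest-point projection to $M$. All periodic points of the extension lie in $M$, and the additional Lyapunov exponents equal $-\infty$. For $\wh x\in\wh X$ write $A_i=Df(x_i)$ and
\[
f(x_i+u)=x_{i+1}+A_iu+E_i(u).
\]
There is a constant $H$ such that $\|E_i(u)\|\leq H\|u\|^{1+\beta}$ for all small $u$, uniformly in $\wh x$ and $i$.

\subsection{Green kernels}
Fix $\chi>0$ and $\ell\geq1$, and put $\kappa=\beta\chi/2$. Let $\Gamma=\Gamma(\chi,\ell)$ be the set of $\wh x\in\wh X$ for which there are matrices $G(i,j)$, $i,j\in\Z$, with
\begin{gather}
G(i+1,j)=A_iG(i,j)+\delta_{i+1,j}I,\qquad G(i,j)=G(i,j+1)A_j+\delta_{i,j}I,\label{e_green}\\
\|G(i,j)\|\leq\ell e^{\kappa|j|-\chi|i-j|}.\label{e_green_bound}
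\end{gather}

The kernel $G=G_{\wh x}$ is unique, even if $\ell$ is allowed to vary. To see this, let $G'$ be another one, fix $j$, and put $V_i=G(i,j)-G'(i,j)$. This sequence is bounded and satisfies $V_{i+1}=A_iV_i$. The second identity in \eqref{e_green} telescopes to
\[
V_i=G(i,-n)V_{-n}-G(i,n+1)V_{n+1}\qquad\text{for }n\geq|i|.
\]
The right-hand side tends to zero, since $\kappa<\chi$.

Conditions \eqref{e_green} and \eqref{e_green_bound} pass to limits. A diagonal argument and uniqueness show that $\Gamma$ is compact and that $G_{\wh x}(0,0)$ is continuous on $\Gamma$.

\begin{lemma}\label{l_katok}
There are $N\in\N$ and $r_1>0$ with the following property. Suppose that $n\geq N$, that $\wh x$ and $\wh x'=\wh f^n\wh x$ lie in $\Gamma$, that $\|G_{\wh x}(0,0)-G_{\wh x'}(0,0)\|\leq1/8$, and that $\delta=\|x_n-x_0\|\leq r_1$. Then there is $y\in M$ with $f^ny=y$ and
\[
\|f^iy-x_i\|\leq5\ell\delta\,e^{-\chi\min\{i,n-i\}/2}\qquad\text{for }0\leq i<n.
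\]
\end{lemma}

\begin{proof}
Choose $N$ with $\ell e^{-\chi N}\leq1/16$. Write $m_i=\min\{i,n-i\}$ and $G=G_{\wh x}$. By uniqueness, $G(i,j)=G_{\wh x'}(i-n,j-n)$. Hence
\[
\|G(i,j)\|\leq\ell e^{\kappa m_j-\chi|i-j|}\quad(0\leq i,j\leq n),\qquad\|G(n,n)-G(0,0)\|\leq1/8.
\]
Let $\mathcal B$ be the compact convex set of $(v,u_0,\dots,u_n)$ with $\|v\|\leq2\delta$ and $\|u_i\|\leq5\ell\delta e^{-\chi m_i/2}$. Define a continuous map on $\mathcal B$ by
\[
u_i'=\bigl(G(i,0)+G(i,n)\bigr)v+\sum_{j=1}^nG(i,j)E_{j-1}(u_{j-1}),\qquad v'=x_n-x_0+u_n'-u_0'.
\]
Since $|m_i-m_j|\leq|i-j|$ and $\kappa=\beta\chi/2$, the sum has norm at most
\[
\ell He^{\chi}(5\ell\delta)^{1+\beta}e^{-\chi m_i/2}\sum_{j\in\Z}e^{-\chi|i-j|/2}\leq\frac\delta4\,e^{-\chi m_i/2},
\]
provided that $r_1$ is small. The first term of $u_i'$ has norm at most $4\ell\delta e^{-\chi m_i}$. Also
\[
\|v'\|\leq\delta+\Bigl(\frac18+\frac1{16}+\frac1{16}\Bigr)2\delta+\frac\delta2=2\delta.
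\]
So the map preserves $\mathcal B$, and it has a fixed point by Brouwer's theorem. By \eqref{e_green}, the fixed point satisfies $u_{i+1}=A_iu_i+E_i(u_i)+\delta_{i+1,n}v$ for $0\leq i<n$. Thus $f$ sends $x_i+u_i$ to $x_{i+1}+u_{i+1}$ for $i<n-1$, and sends $x_{n-1}+u_{n-1}$ to $x_n+u_n-v=x_0+u_0$. Take $y=x_0+u_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p_blocks}}
The coordinates $x_i$ with $|i|\leq k$ are uniformly continuous functions of $x_{-k}$. Hence there are $k\in\N$ and $r_2>0$ such that
\[
\|G_{\wh x}(0,0)-G_{\wh x'}(0,0)\|\leq1/8\quad\text{if }\wh x,\wh x'\in\Gamma\text{ and }\|x_{-k}-x'_{-k}\|\leq r_2.
\]
Increase $N$ so that $N\geq k$. For $t\in\N$, let $\Lambda(\chi,\ell,t)$ be the compact set of $\wh x$ such that
\[
\wh f^k\wh x\in\Gamma,\qquad\dist(x_0,Y)\geq1/t,\qquad\|x_i-x_0\|\geq1/t\quad\text{for }1\leq i\leq N.
\]

This is a closing block. Suppose that it contains $\wh x$ and $\wh f^n\wh x$, and that $r=\|x_n-x_0\|$ is small enough in terms of $\chi,\ell,t$. Then $n>N$. Let $L\geq1$ be a Lipschitz constant of $f$ on $M$. Lemma~\ref{l_katok} applies to $\wh f^k\wh x$ with $\delta\leq L^kr$ and gives a periodic point $y'$. Put $y=f^{n-k}y'$. For $k\leq i<n$, the lemma compares $f^iy$ with $x_i$. For $0\leq i<k$, it compares $f^iy$ with $x_{n+i}$, and $\|x_{n+i}-x_i\|\leq L^kr$. Summing, we get
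\[
\sum_{i=0}^{n-1}\|f^iy-x_i\|^\alpha\leq\Bigl(k+\frac{2(5\ell)^\alpha}{1-e^{-\alpha\chi/2}}\Bigr)L^{k\alpha}r^\alpha.
\]
For small $r$ this also gives $\|y-x_0\|<1/t$. So $y\notin Y$, and therefore $y\in X$. This proves \eqref{e_closing} for $d^\alpha$.

Take all these blocks with $\chi$ rational and $\ell,t\in\N$. Let $\nu$ be nonatomic, ergodic, and hyperbolic. Apply Proposition~\ref{p_dichotomy} to $Df\circ\pi$ over $(\wh f,\wh\nu)$, decreasing $\chi$ to a rational number. With $\omega_j=\wh f^j\wh x$, the matrices
\[
G(i,j)=\begin{cases}A^{i-j}(\omega_j)P(\omega_j)&\text{if }i\geq j,\\-A^{i-j}(\omega_j)(I-P(\omega_j))&\text{if }i<j\end{cases}
\]
satisfy \eqref{e_green}, and they satisfy \eqref{e_green_bound} when $\ell\geq K(\wh x)$. Thus $\wh\nu(\Gamma(\chi,\ell))>0.999$ for some $\ell$. The periodic points and the countable set $Y\cap X$ are $\nu$-null. Hence $\wh\nu(\Lambda(\chi,\ell,t))\to\wh\nu(\Gamma(\chi,\ell))$ as $t\to\infty$. \qed

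\section{Proofs of genericity of the locking property}\label{s_generic}

\begin{proof}[Proof of Theorem~\ref{t_smooth}]
Apply Theorem~\ref{t_block}, with the metric $d^\alpha$, to each block of Proposition~\ref{p_blocks}. Remove the resulting nowhere dense sets from $\Lip(X,d^\alpha)$. Remove also the members of $\sP(X)$ that are not locked. By Lemma~\ref{l_lock} they lie in the boundary of the open set $\Lock(X,d^\alpha)$. What remains is residual.

If a remaining potential is not locked, then it has no periodic maximizing measure, so its ergodic maximizing measures are nonatomic. By Proposition~\ref{p_blocks}, none of them is hyperbolic. The last assertion follows from Baire's theorem and the existence of ergodic maximizing measures.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_entropy}]
For these systems every ergodic measure of positive entropy is hyperbolic. This follows from Ruelle's inequality \cite{Ru78}, applied also to $f^{-1}$ in the case of a surface diffeomorphism. So in both alternatives of Theorem~\ref{t_smooth}, the ergodic maximizing measures have zero entropy. Almost all ergodic components of a maximizing measure are maximizing, and the corollary follows.
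\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_TCE}]
Statement (i) follows from Theorem~\ref{t_smooth} and Lemma~\ref{l_TCE}. For the other two we use the following.

\smallskip
\emph{Claim.} If a periodic orbit $\O$ maximizes $\phi\in\Lip(X,\sigma)$, then $\phi-t\,\sigma(\cdot,\O)\in\Lock(X,\sigma^\alpha)$ for all $t>0$ and $\alpha\in(0,1]$.

\smallskip
Put $g=\sigma(\cdot,\O)^\alpha\leq2$. By Lemma~\ref{l_TCE}, $\O$ is repelling or attracting. So there are $n\in\N$ and a neighborhood $U$ of $\O$ such that either $g\circ f^n\geq2g$ on $U$, or $g\circ f^n\leq g/2$ on $U$. For an invariant measure $\nu$ we have $\langle g\circ f^n,\nu\rangle=\langle g,\nu\rangle$. In both cases this gives
\[
\langle g,\nu\rangle\leq4\,\nu(X\setminus U)\leq C_1\langle\sigma(\cdot,\O),\nu\rangle,
\]
with $C_1$ independent of $\nu$. By Lemma~\ref{l_lock} for the metric $\sigma^\alpha$, the orbit $\O$ uniquely maximizes $\phi-t\,\sigma(\cdot,\O)+\psi$ whenever $C_1C_\O|\psi|_{\sigma^\alpha}<t$. This proves the claim.

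By (i) and the claim, $\Lip(X,\sigma)\cap\Lock(X,\sigma^\alpha)$ is dense in $\Lip(X,\sigma)$. For $\alpha<1$, the space $\Lip(X,\sigma)$ embeds continuously and densely in $\lip(X,\sigma^\alpha)$ \cite[Corollary~8.28]{We18}. This proves (ii).

For (iii), let $\phi\in C^1(\wh\C)$. Choose $\psi$ of small Lipschitz norm with $\phi+\psi\in\Lock(\wh\C,\sigma^{1/2})$. Convolution over the rotation group gives smooth functions $\psi_n$ that converge uniformly to $\psi$ and have no larger Lipschitz norm. They converge to $\psi$ in $\Lip(\wh\C,\sigma^{1/2})$. So for large $n$ the function $\phi+\psi_n$ belongs to $\Lock(\wh\C,\sigma^{1/2})$, and hence to $\Lock(\wh\C,\sigma)$. It is $C^1$-close to $\phi$. Openness is immediate.
\end{proof}

\section{Proof of Theorem~\ref{t_fail}}\label{s_fail}

\subsection{The two maps}
Consider the Latt\`es map
\[
L(z)=\frac{4z(1-z^2)}{(1+z^2)^2}=1-\Bigl(\frac{z^2+2z-1}{z^2+1}\Bigr)^2.
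\]
It is odd, and $L(0)=L(1)=L(\infty)=0$. It has six simple critical points, with critical values $1$, $-1$, and $\infty$. The fraction in parentheses is a diffeomorphism of $[0,1]$ onto $[-1,1]$. So $bL$ is unimodal on $[0,1]$, with a quadratic critical point $c=\sqrt2-1$. This point is fixed for $b=c$, and both branches are onto for $b=1$. By kneading theory \cite[Chapter~II]{dMvS93}, there is $b\in(c,1)$ for which $bL$ is infinitely renormalizable of period-doubling type.

Let $f$ be this map, or the Feigenbaum polynomial with its critical point $c=0$. For $n\geq0$ and $i\in\Z/2^n\Z$, let $K_{n,i}$ be the closure of $\{f^m(c):m\equiv i \bmod 2^n\}$. Let $I_{n,i}\subseteq\R$ be its convex hull, and put $K=K_{0,0}$. For fixed $n$ these intervals are disjoint, and $f$ permutes both the sets $K_{n,i}$ and the intervals $I_{n,i}$ cyclically.

We use D.~Sullivan's real bounds \cite[Section~VI.2]{dMvS93} in the following form. There is $a\in(0,1/3]$ such that the two intervals of level $n+1$ in $I_{n,i}$, and the gap between them, each have length at least $a|I_{n,i}|$. It follows that lengths shrink by a factor of at most $1-2a$ at each level, and that
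\begin{equation}\label{e_gap}
\dist(I_{n,i},I_{n,i'})\geq a\max\{|I_{n,i}|,|I_{n,i'}|\}\qquad\text{for }i\neq i'.
\end{equation}
In this section $\dist$ is Euclidean. The Cantor set $K$ contains no periodic point. It carries a unique invariant probability measure $\mu$, which gives mass $2^{-n}$ to each $K_{n,i}$ and is nonatomic.

For $f=bL$ we have $K\subseteq(0,1)$, and the closure of the postcritical set is $K\cup(-K)\cup\{0,\infty\}$. The fixed point $0$ has multiplier $4b>1$. Thus no critical orbit lies in an attracting or parabolic basin. The closure of the postcritical set does not separate the sphere, so there is no rotation domain either. By the classification of Fatou components, $J(f)=\wh\C$. For the polynomial, the same argument leaves only the basin of infinity, so $K\subseteq J(f)$.

\subsection{Slow escape from the Cantor set}
Put $\tau=a/2$ and
\[
V_{n,i}=\{x\in\C:\dist(x,K_{n,i})<\tau|I_{n,i}|\},\qquad V_n=\bigcup_iV_{n,i}.
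\]
By \eqref{e_gap} this union is disjoint. We have $V_{n+1,i}\subseteq V_{n,i}$ and $\bigcap_nV_n=K$. The real bounds and \eqref{e_gap} also give
\begin{equation}\label{e_far}
\dist(x,K)\geq\tau a^k|I_{n,i}|\qquad\text{for }x\in V_{n,i}\setminus V_{n+k}.
\end{equation}

\begin{lemma}\label{l_escape}
There is $k\in\N$ such that $f^j(V_{n,i}\cap V_{n+k})\subseteq V_{n,i+j}$ for all $n$, $i$, and $1\leq j\leq2^n$.
\end{lemma}

\begin{proof}
Fix $a'\in(0,a]$, with $a'<\min K$ if $f=bL$. Let $D$ be the open disk of radius $(1/2+a')|I_{n,i+j}|$ centered at the midpoint of $I_{n,i+j}$. The critical values of $f^j$ that can lie in $D$ are the points $f^m(c)$ with $1\leq m\leq j$ and $m\equiv i+j \bmod 2^n$. There is at most one such point.

Let $W$ be the component of $f^{-j}(D)$ containing $I_{n,i}$. It does not contain $\infty$. There are conformal isomorphisms $h\colon\D\to W$ and $g\colon\D\to D$ with $g(0)\in I_{n,i+j}$ and $f^j(h(\zeta))=g(\zeta^q)$. No critical point is periodic, so $q\leq2^6$. The hyperbolic diameter of $I_{n,i+j}$ in $D$ depends only on $a'$. Hence $h^{-1}(I_{n,i})$ lies in a fixed compact subset of $\D$. By Koebe's theorems there is a constant $b_0>0$ such that $W$ contains the disk of radius $b_0|I_{n,i}|$ about each $z\in I_{n,i}$. On this disk, the Schwarz lemma gives
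\[
|f^j(x)-f^j(z)|\leq\frac{2|I_{n,i+j}|}{b_0|I_{n,i}|}\,|x-z|.
\]
If $x\in V_{n,i}\cap V_{n+k}$, then $|x-z|<\tau(1-2a)^k|I_{n,i}|$ for some $z\in K_{n,i}$. It suffices to take $k$ with $2(1-2a)^k\leq b_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_fail}]
We show that there is $C_2$ such that
\begin{equation}\label{e_vertex}
|\langle\psi,\nu\rangle-\langle\psi,\mu\rangle|\leq C_2|\psi|_{\sigma^\alpha}\langle\sigma(\cdot,K)^\alpha,\nu\rangle
\end{equation}
for all $\psi\in\Lip(J(f),\sigma^\alpha)$ and $\nu\in\MMM(J(f),f)$. We may assume that $|\psi|_{\sigma^\alpha}=1$. Implicit constants below depend only on $f$ and $\alpha$. Note that the chordal and Euclidean metrics are comparable on $V_0$.

Let $\psi_{n,i}$ be the $\mu$-average of $\psi$ over $K_{n,i}$. For $n\geq1$ put $\Delta_{n,i}=\psi_{n,i}-\psi_{n-1,i}$. Then
\[
\sum_{i\in\Z/2^n\Z}\Delta_{n,i}=0\qquad\text{and}\qquad|\Delta_{n,i}|\lesssim|I_{n,i}|^\alpha.
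\]
Let $u_n$ equal $\Delta_{n,i}$ on $V_{n,i}$ and vanish outside $V_n$. The series $\sum_nu_n$ converges uniformly. The remainder $u=\psi-\langle\psi,\mu\rangle-\sum_nu_n$ vanishes on $K$. It equals $\psi-\psi_{n,i}$ on $V_{n,i}\setminus V_{n+1}$, and $\psi-\langle\psi,\mu\rangle$ outside $V_0$. By \eqref{e_far}, $|u|\lesssim\sigma(\cdot,K)^\alpha$ on $J(f)$.

Put $v_n=\min_i\nu(V_{n,i})$. Lemma~\ref{l_escape} and the invariance of $\nu$ give $v_n\geq\nu(V_{n,i}\cap V_{n+k})$ for every $i$. Using \eqref{e_far} again, we obtain
\begin{align*}
|\langle u_n,\nu\rangle|&=\Bigl|\sum_i\Delta_{n,i}\bigl(\nu(V_{n,i})-v_n\bigr)\Bigr|\\
&\lesssim\sum_i|I_{n,i}|^\alpha\,\nu(V_{n,i}\setminus V_{n+k})\lesssim\int_{V_n\setminus V_{n+k}}\sigma(\cdot,K)^\alpha\,\mathrm d\nu.
\end{align*}
Each point lies in at most $k$ of the sets $V_n\setminus V_{n+k}$. Summing over $n$ proves \eqref{e_vertex}.

Finally, let $\phi=-\sigma(\cdot,K)^\alpha+\psi$ with $C_2|\psi|_{\sigma^\alpha}<1$. By \eqref{e_vertex},
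\[
\langle\phi,\nu\rangle-\langle\phi,\mu\rangle\leq\bigl(C_2|\psi|_{\sigma^\alpha}-1\bigr)\langle\sigma(\cdot,K)^\alpha,\nu\rangle.
\]
This is negative unless $\nu(K)=1$, that is, unless $\nu=\mu$. These potentials $\phi$ form the required open set.
\end{proof}

\begin{thebibliography}{HLMXZ25}

\bibitem[As13]{As13} M.~Aspenberg, The Collet--Eckmann condition for rational functions on the Riemann sphere. \emph{Math. Z.} 273 (2013).

\bibitem[BZ15]{BZ15} J.~Bochi and Y.~Zhang, Note on robustness of periodic measures in ergodic optimization. Unpublished note, 2015.

\bibitem[BQ07]{BQ07} X.~Bressaud and A.~Quas, Rate of approximation of minimizing measures. \emph{Nonlinearity} 20 (2007).

\bibitem[BK98]{BK98} H.~Bruin and G.~Keller, Equilibrium states for S-unimodal maps. \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem[Co16]{Co16} G.~Contreras, Ground states are generically a periodic orbit. \emph{Invent. Math.} 205 (2016).

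\bibitem[DF18]{DF18} D.~Dragi\v{c}evi\'c and G.~Froyland, H\"older continuity of Oseledets splittings for semi-invertible operator cocycles. \emph{Ergodic Theory Dynam. Systems} 38 (2018); arXiv:1603.01421.

\bibitem[GG24]{GG24} B.~Gao and R.~Gao, On ergodic optimization for unimodal maps. arXiv:2405.18083.

\bibitem[HHJL26]{HHJL26} Z.~Hao, Y.~Huang, O.~Jenkinson, and Z.~Li, Joint typical periodic optimization: systems with stable hyperbolicity. arXiv:2605.01550.

\bibitem[HKL26]{HKL26} Z.~Hao, I.~Koval, and Z.~Li, Prevalence of the periodicity of maximizing measures. arXiv:2611.34744.

\bibitem[HJXZ26a]{HJXZ26a} W.~Huang, O.~Jenkinson, L.~Xu, and Y.~Zhang, Typical periodic optimization for dynamical systems: symbolic dynamics. \emph{Invent. Math.} (2026); arXiv:2603.07224.

\bibitem[HJXZ26b]{HJXZ26b} W.~Huang, O.~Jenkinson, L.~Xu, and Y.~Zhang, Beta-shifts without typical periodic optimization. arXiv:2610.03619.

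\bibitem[HLMXZ25]{HLMXZ25} W.~Huang, Z.~Lian, X.~Ma, L.~Xu, and Y.~Zhang, Ergodic optimization theory for a class of typical maps. \emph{J. Eur. Math. Soc.}, doi:10.4171/JEMS/1652.

\bibitem[HO96]{HO96} B.~R.~Hunt and E.~Ott, Optimal periodic orbits of chaotic systems. \emph{Phys. Rev. Lett.} 76 (1996).

\bibitem[Ka80]{Ka80} A.~Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 51 (1980).

\bibitem[LZ25]{LZ25} Z.~Li and Y.~Zhang, Ground states and periodic orbits for expanding Thurston maps. \emph{Math. Ann.} 391 (2025); arXiv:2303.00514.

\bibitem[dMvS93]{dMvS93} W.~de~Melo and S.~van~Strien, \emph{One-dimensional dynamics}. Springer, 1993.

\bibitem[Mo08]{Mo08} I.~D.~Morris, Maximizing measures of generic H\"older functions have zero entropy. \emph{Nonlinearity} 21 (2008).

\bibitem[NS98]{NS98} T.~Nowicki and D.~Sands, Non-uniform hyperbolicity and universal bounds for S-unimodal maps. \emph{Invent. Math.} 132 (1998).

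\bibitem[PRS03]{PRS03} F.~Przytycki, J.~Rivera-Letelier, and S.~Smirnov, Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps. \emph{Invent. Math.} 151 (2003).

\bibitem[QS12]{QS12} A.~Quas and J.~Siefken, Ergodic optimization of super-continuous functions on shift spaces. \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem[Ru78]{Ru78} D.~Ruelle, An inequality for the entropy of differentiable maps. \emph{Bol. Soc. Brasil. Mat.} 9 (1978).

\bibitem[We18]{We18} N.~Weaver, \emph{Lipschitz algebras}, 2nd ed. World Scientific, 2018.

\bibitem[YH99]{YH99} G.~Yuan and B.~R.~Hunt, Optimal orbits of hyperbolic systems. \emph{Nonlinearity} 12 (1999).

\end{thebibliography}

\end{document}
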